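# Homoclinic Cells and Finiteness of Homoclinic Classes for Dissipative Hénon Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a real Hénon map with Jacobian $b$, $0<|b|<1$, and let $\chi>0$. It is shown that the saddle orbits whose positive Lyapunov exponent is at least $\chi$ fall into finitely many homoclinic classes. This answers a question of Crovisier and Pujals for all dissipative Hénon maps. With topological crossing in place of transversality, the same holds for every mildly dissipative $C^\infty$ diffeomorphism of the disk.

## 1 Introduction

Smale's spectral decomposition sorts the saddle orbits of an Axiom A surface diffeomorphism into finitely many classes. Two orbits share a class when they are *homoclinically related*: the unstable manifold of each meets the stable manifold of the other transversally. Without hyperbolicity the relation still makes sense, but finiteness is lost. The period doubling cascades of Gambaudo, van Strien & Tresser [GST] already have infinitely many classes.

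Along such a cascade the positive exponents tend to zero. Crovisier & Pujals [CP2, §3.3] conjectured that in the Hénon family this is unavoidable: for any infinite sequence of pairwise unrelated saddles, $\min(|\lambda^-|,|\lambda^+|)\to0$. They noted that the work of Crovisier, Pujals & Tresser [CPT] confirms this for mildly dissipative maps of zero entropy. More recently [CP3] they proved finiteness of nontrivial classes for mildly and sufficiently dissipative maps with nonrecurrent critical set.

For any $C^\infty$ diffeomorphism of a closed surface, Buzzi, Crovisier & Sarig [BCS] showed that only finitely many classes have entropy above a given positive number. This does not decide the conjecture, because a periodic orbit carries no entropy, however large its exponents.

The main result, made precise in Theorems 2.2 and 2.3, needs no assumption on entropy or recurrence:

*A real Hénon map with $0<|b|<1$ has, for each $\chi>0$, only finitely many homoclinic classes containing a saddle of exponent at least $\chi$.*

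Inversion covers $|b|>1$. The conservative case $|b|=1$ is not treated.

The starting point is Hirsch's theorem [Hi] that a cell bounded by a homoclinic loop has fixed point index $1$ or $2$. Since it holds for homeomorphisms, it can be applied after closing a recurrent unstable branch by a merely continuous perturbation, in the spirit of Pixton [Pi]. It follows that every unstable branch is caught by something stable under approximation, and so are the unstable curves that pass near it. An infinite family of unrelated saddles is then forced to accumulate on a finite cycle of tangencies. Dissipation excludes this, by an estimate going back to Gavrilov & Šilnikov [GS] and Homburg & Weiss [HW].

Section 2 states the theorem and derives the applications. Sections 3 and 4 prove it, and Section 5 checks its hypothesis for Hénon maps.

## 2 The main result and applications

$D\subset\mathbf R^2$ is a closed disk, and $f:D\to\operatorname{Int}D$ is a $C^k$ embedding, $k\ge2$, extended to a diffeomorphism of the plane. We assume $|\det Df|\le\beta<1$ on $D$ and put $\Lambda=\bigcap_{n\ge0}f^n(D)$.

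An ergodic measure on $\Lambda$ not carried by a hyperbolic sink has exponents $\lambda^-\le\log\beta<0\le\lambda^+$. For almost every $z$, the points whose orbits approach that of $z$ exponentially form an injectively immersed line, the *stable curve* $W^s(z)$. The point $z$ divides it into two *branches*. Stable curves are equal or disjoint. A *saddle* is a periodic point $p\in\Lambda$ with $\lambda^+>0$; its unstable curve $W^u(p)$ lies in $\Lambda$.

**Hypothesis 2.1.**

- $E\subset D$ is relatively open, possibly empty, with $f(\overline E)\subset E$. The compact invariant set $K$ consists of the points of $\Lambda$ whose orbits never enter $E$.
- (M) For every ergodic measure on $K$ not carried by a hyperbolic sink, and almost every $z$, neither branch of $W^s(z)$ is contained in $\Lambda$.

The mildly dissipative maps of [CP1, CPT] satisfy this with $E=\varnothing$.

Let $p\in K$ be periodic and not a hyperbolic sink. A branch of $W^s(p)$ contained in $D$ would lie in $\Lambda$. So each branch has a point outside $D$, whose backward iterates stay outside $D$. Hence every component of $W^s(p)\cap\operatorname{Int}D$, in the topology of the line, is a crosscut of $D$. We call it a *leaf* of $p$.

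A curve *crosses* a leaf if it has points on both sides of it. For saddle orbits $O,O'\subset K$, write $O\to O'$ if the unstable curve of some point of $O$ crosses a leaf of some point of $O'$. The orbits are *related* if $O\to O'\to O$. This is an equivalence relation, by (3.1) below.

**Theorem 2.2.** *Assume Hypothesis 2.1. Let $R=\log\max_D\|Df\|$ and $\chi>\max(0,R/k)$. Then the saddle orbits in $K$ with $\lambda^+\ge\chi$ fall into finitely many classes of related orbits. If $f$ is $C^\infty$, this holds for every $\chi>0$.*

### 2.1 Hénon maps

Let $H(x,y)=(P(x)-by,\,x)$, where $P$ is a real polynomial of degree at least $2$.

**Theorem 2.3.** *Suppose $|b|\ne0,1$. If $O_1,O_2,\dots$ are distinct saddle orbits of $H$, no two homoclinically related, then $\min(|\lambda^-(O_n)|,\lambda^+(O_n))\to0$.*

We need the following lemma, a form of a result of Churchill & Rod [CR].

**Lemma 2.4.** *Let $p$ be a saddle of an analytic surface diffeomorphism. Suppose analytic arcs $\gamma,\gamma'$ pass from one side to the other of $W^s(p)$ and $W^u(p)$ respectively, at points other than $p$. Then a forward iterate of $\gamma$ meets $\gamma'$ transversally.*

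*Proof.* Take analytic coordinates whose axes are the local invariant curves. An iterate of the map has the form $F=(xA(x,y),\,yB(x,y))$ with $A>1>B>0$. After iteration, $\gamma$ and $\gamma'$ enter a common quadrant of a small box, from $(0,y_0)$ and $(x_0,0)$ respectively.

In the coordinates $(\log|x|,\log|y|)$ we have $DF=I+O(|x|+|y|)$. Therefore $DF^n$ is uniformly close to $I$ along orbit segments in the box. The contacts have finite order, so in these coordinates short initial pieces of $\gamma$ and $\gamma'$ are nearly horizontal and nearly vertical respectively. For large $n$, an orbit segment of length $n$ in the box joins the two pieces. The resulting intersection is transverse. ∎

*Proof of Theorem 2.3.* The inverse of $H$ is conjugate to a Hénon map of Jacobian $1/b$, so assume $|b|<1$. Choose $r$ with $|P(x)|\ge3|x|$ for $|x|\ge r$, and put
$$V=[-r,r]^2,\qquad V^+=\{|x|>\max(|y|,r)\}.$$
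Let $\psi$ be a bounded odd $C^\infty$ function with $0<\psi'\le1$, equal to the identity on so large an interval that $f=(\psi\times\psi)\circ H$ agrees with $H$ near $V$. Then $f$ embeds a large disk $D$ in its interior, $|\det Df|\le|b|$, and $f(\overline{V^+})\subset V^+$. Put $E=V^+\cap D$.

If the maximum of $|y|$ on $K$ exceeded $r$, the preimage of a maximizing point would lie in $\overline{V^+}$, which misses $K$. It follows that $K\subset V$. Bounded orbits of $H$ lie in $V$ for the same reason, so $K$ is their union. Condition (M) is proved in Section 5.

By Theorem 2.2, an infinite family of orbits with $\lambda^+\ge\chi$ contains two distinct related orbits $O,O'$. Heteroclinic orbits between them lie in $K$, so they are orbits of $H$, and the curves are analytic near them. The intersections are isolated, since otherwise analytic continuation would make the curves coincide. Lemma 2.4 at $O'$ gives a transverse homoclinic point of $O$. Lemma 2.4 at $O$ then gives a transverse intersection of $W^u(O)$ with $W^s(O')$. By symmetry, $O$ and $O'$ are homoclinically related. ∎

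### 2.2 Homoclinic points

A saddle orbit with no transverse homoclinic point is alone in its class. Hence:

**Corollary 2.5.** *If $0<|b|<1$ and $\chi>0$, all but finitely many saddles of $H$ with $\lambda^+\ge\chi$ have a transverse homoclinic point.*

## 3 Homoclinic cells and unstable branches

In this section (M) is used only in Corollary 3.3.

The set $\Lambda$ has area zero and connected complement. So no compact subset of $\Lambda$ separates the plane, and by Janiszewski's theorem:

**(T)** *The intersection of two subcontinua of $\Lambda$ is connected.*

Throughout, $F$ denotes an even iterate of $f$. Let $p\in\Lambda$ be a fixed point of $F$ that is not a hyperbolic sink. Call it *direct* if its eigenvalues are positive and *twisted* if they are negative.

If $p$ is direct, the reduction theorem [KP] gives a topological chart, called a *box*, in which
$$F(x,y)=(\kappa(x),\,y/2).$$
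Here $\kappa$ is increasing and the vertical axis is the local stable curve. If $p$ is twisted we use a box for $F^2$; then $F$ exchanges the two sides of the axis.

The side $x>0$ is *repelling* if $\kappa(x)>x$ for small $x>0$. We then normalize to $\kappa(x)=2x$. The iterates of the half-axis $U_{\rm loc}=\{x>0,\,y=0\}$ form an *unstable branch* $U\subset\Lambda$. A side that is not repelling contains arbitrarily small forward invariant open half-boxes, in which every orbit converges to a fixed point. We call these *absorbing*.

The formula for $F$ gives at once:

**(3.1)** *Let $\gamma_n$ be arcs in the box whose $x$-coordinates cover $[t_n,c]$, where $t_n\to0$ and $c>0$. If $j_n\to\infty$ slowly enough, every compact arc of $U$ is a Hausdorff limit of subarcs of $F^{j_n}(\gamma_n)$.*

In particular, iterates of a curve crossing a leaf of $p$ approximate every compact arc of the unstable branches of $p$.

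If a stable branch of a periodic point lies in $\Lambda$ and meets an unstable branch, then by (T) and invariance the two coincide. Such a branch is a *connection*.

Parametrize a branch $B$ away from its base point, and let $L(B)$ be its limit set as $t\to\infty$. A compact set $N\subset\Lambda$ is *tame* if it contains no hyperbolic sink and no connection, and misses all sufficiently small absorbing half-boxes at each of its periodic points.

**Lemma 3.1.** *Let $B$ be a stable or unstable branch of a periodic point, contained in a tame set, and let $p\in L(B)$ be periodic. Then $B(t_n)\to p$ within an open repelling side for some $t_n\to\infty$, and $L(B)$ contains the unstable branch $U$ on that side.*

*Proof.* Suppose a tail of $B$ meets a small box only in the vertical axis. This is impossible for stable $B$, because stable curves are injective and pairwise disjoint. An unstable $B$ would contain a fundamental domain of a stable branch, and so be a connection. Thus the $t_n$ exist, and the side is repelling by tameness.

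Suitable forward iterates of the points $B(t_n)$ converge to some $u\in U$. If $B$ is unstable, their parameters increase, so $u\in L(B)$. If $B$ is stable, then $u\notin B$, and again $u\in L(B)$. The invariant continuum $L(B)$ contains $p$ and $u$, so it contains $U$ by (T). ∎

We use the following case of Hirsch's theorem [Hi]. *Let $G$ be an orientation preserving surface homeomorphism, conjugate to $(2x,y/2)$ near a fixed point $q$. Let $V$ be an open 2-cell bounded by a simple loop made of a stable arc and an unstable arc issuing from $q$. Then the fixed point index of $G$ in $V$ is $1$ or $2$.*

**Proposition 3.2.** *If $B$ is as in Lemma 3.1 and $F(B)=B$, then $L(B)$ contains a twisted fixed point of $F$.*

*Proof.* Suppose all fixed points in $L=L(B)$ are direct. By tameness they are isolated in $L$, hence finite in number. Choose disjoint boxes around them whose nonrepelling halves miss $L$.

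An invariant nonseparating continuum contains a fixed point, by Cartwright & Littlewood [CL]. So Lemma 3.1 shows that $L$ contains an unstable branch of a fixed point, and that the limit set of each such branch contains another. By finiteness, some such branch $U$, based at $q$, satisfies $U\subset L(U)$.

*Closing the branch.* Let $w$ be the first point at which $U$ returns to the square $[-\epsilon,\epsilon]^2$ about $q$. It is off the horizontal axis; say it is above. Let $\Theta$ be a thin rectangular neighborhood of the horizontal segment from $w$ to the vertical axis. Let $J$ be the vertical segment from $q$ to the top of $\Theta$. We can take $\Theta$ disjoint from $F(\Theta)$, from $F(J)$, and from the arc $U[q,F^{-1}w]$.

Let $h$ be a homeomorphism supported in $\Theta$ with $h(w)\in J$, and put $G=h\circ F$. Since $F(\Theta)\cap\Theta=\varnothing$, the maps $G$ and $F$ have the same fixed points and agree near them. For $G$, the arc $J$ is stable and $h(U[q,w])$ is unstable. Following the latter until it first returns to $J$ gives a simple homoclinic loop. It bounds a cell $V$ and misses all the nonrepelling half-boxes.

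*Counting indices.* The continuum $L$ has area zero and a neighborhood basis of disks. So for small $\epsilon$, the cell $V$ lies in any prescribed neighborhood of $L$. Then $V$ has too little area to contain a nonrepelling half-box, and hence misses all of them. Moreover its fixed points lie in the boxes. They are therefore centers of boxes with two repelling sides, and each has index $-1$.

If $q$ has a nonrepelling side, redefine $G$ in that half-box to make it repelling; this does not alter $G$ on $\overline V$. Hirsch's theorem now gives $V$ positive index, a contradiction. ∎

The next statement resembles the stabilization of periodic points in [CPT], but allows positive entropy.

**Corollary 3.3.** *Under Hypothesis 2.1, every unstable branch $U$ of a periodic point of $K$ has one of these properties:*

1. *$U$ crosses a leaf of a periodic point that has an unstable branch;*
2. *some orbit from $U$ enters $E$ or converges to a hyperbolic sink;*
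3. *$U$ meets arbitrarily small absorbing half-boxes at some periodic point.*

*Proof.* If (2) and (3) fail, $\overline U$ lies in $K$ and is tame, since (M) excludes connections. Choose $F$ preserving $U$. By Proposition 3.2 and Lemma 3.1, $U$ approaches a twisted fixed point within a repelling side. By invariance it does so on both sides. ∎

## 4 Limits of unrelated saddles

The first lemma uses the elementary part of Yomdin's reparametrization method [Yo].

**Lemma 4.1.** *There is $\delta>0$ such that, in every saddle orbit with $\lambda^+\ge\chi$, the points with $\operatorname{diam}W^u\ge\delta$ have proportion at least $\delta$.*

*Proof.* We may take $k$ finite. Fix $l$, and put $G=f^l$ and $A=2e^{Rl}$. Call $\sigma:[-1,1]\to D$ *bounded* if its derivatives of orders $1,\dots,k$ have norm at most $\epsilon$. For $\epsilon$ small, depending on $l$, the chain rule bounds those of $G\sigma$ by $A\epsilon$. So $t\mapsto G\sigma(t/A)$ is bounded.

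If the image of $G\sigma$ has diameter at most $\epsilon$, less rescaling suffices. The curve $G\sigma(A^{-1/k}t)$ has $k$-th derivative and oscillation at most $\epsilon$. By the Landau–Kolmogorov inequality, $G\sigma(A^{-1/k}t/C_k)$ is bounded, for a constant $C_k\ge1$.

Iterate this, starting with a small arc of $W^u(p)$ centered at $p$, and average over the points $p$ of the orbit. If $\pi$ is the proportion of points with $\operatorname{diam}W^u>\epsilon$, the derivative at $t=0$ gives
$$l\lambda^+\le(\pi+1/k)\log A+\log C_k.$$
Since $\chi>R/k$, a large $l$ bounds $\pi$ from below. ∎

We use two facts from Pesin theory about a nonatomic ergodic measure $\nu$ on $K$.

**(P1)** If $\lambda^+(\nu)>0$, almost every point lies in arbitrarily small Jordan domains bounded alternately by two stable and two unstable arcs of a saddle orbit. That orbit can be taken in $K$, with arbitrarily large period ([Ka]; [BCS, §2]).

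**(P2)** Up to a null set, $K$ is a countable union of compact *blocks*, on which stable arcs of a given length vary continuously and shrink uniformly under iteration [BP]. Each stable curve has measure zero. Hence almost every point of a subset $Y$ of a block is approached, from both sides of its stable curve, by subsets of $Y$ of positive measure.

Suppose Theorem 2.2 is false. Take pairwise unrelated saddle orbits $O_n\subset K$ with $\lambda^+\ge\chi$. Their periods tend to infinity, since hyperbolic points of a given period are isolated. By Ramsey's theorem we may assume one of the following:

- **Case I:** $O_m\not\to O_n$ whenever $m<n$.
- **Case II:** $O_n\not\to O_m$ whenever $m<n$.

We may also assume that $O_n\to X$ in the Hausdorff metric, and that the families of compact subarcs of $W^u(O_n)$ converge to a compact family $\mathcal A$ of continua. Then $M=\bigcup\mathcal A$ is the limit of $\overline{W^u(O_n)}$, and $X\subset M\subset\Lambda$.

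A *corner* is an open quadrant $Q$ on a repelling side of a periodic point $p\in X$. We write it as $x,y>0$, and call the adjacent unstable branch $U$ its branch. The corner is *visited* if $\liminf\operatorname{dist}(p,O_n\cap Q)=0$.

An absorbing half-box misses $O_n$ for large $n$, and so misses $X$. Thus every periodic point $p\in X$ has a visited corner, and every quadrant in which $X$ accumulates at $p$ is one.

**Lemma 4.2.** *Given a corner $Q$ and $\delta>0$, there are $C\ge2$ and $c>0$ with the following properties, for $w\in Q$ with $x(w)\le c/C$ and $y(w)<c/2$.*

*(a) An unstable curve through $w$ of diameter at least $\delta$ contains an arc in the box from $w$ to the line $x=0$ or $x=c$, along which $y(w)/2<y<2y(w)$.*

*(b) Let $w$ lie on a leaf of a periodic point of $X$, or of $O_n$ with $n$ large. The leaf contains an arc in the box from $w$ to the line $y=c$ or $y=-c$, along which $x(w)/C<x<Cx(w)$.*

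In (b) we say the leaf *rises* if the arc reaches $y=c$. Otherwise $U$ crosses the leaf.

*Proof.* (a) By (M), some point $(0,y_0)$ with $y_0>0$ is outside $\Lambda$. For small $c$, invariance shows that all the segments $[0,c]\times\{2^{-j}y_0\}$, $j\ge0$, miss $\Lambda$. Take $c$ so small that $[0,c]^2$ has diameter less than $\delta$. The curve must leave this square between two consecutive segments.

(b) It suffices to show that $x$ varies by a factor less than $C$ on any arc of such a leaf in $(0,c]\times[-c,c]$. If $C$ is large and $c$ small, an arc violating this has an iterate with a subarc close to any prescribed compact arc of $U$. Apply Corollary 3.3.

In case (1), a stable arc in $\operatorname{Int}D$ would cross a leaf, which is impossible. In case (2), it would contain a point attracted to $E$ or to a hyperbolic sink, also impossible. In case (3), it would meet a small absorbing half-box at a point $a$. That half-box misses $W^s(a)$. Its orbits converge to $a$ or to a fixed point of a larger absorbing half-box, and the latter misses $X$ and $O_n$. ∎

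The arc in (a), or a forward iterate of it, contains an arc in $Q$ whose $x$-coordinates cover $[x(w),c]$. So (3.1) yields:

**(4.1)** *If $w\in Q$ is close enough to $p$ and lies on an unstable curve of diameter at least $\delta$, an iterate of that curve has a subarc as close as we like to a given compact arc of $U$.*

**Lemma 4.3.** *Let $\nu$ be a nonatomic ergodic measure on $K$, and $\delta>0$. Almost every $z$ has a neighborhood $N$ and a constant $c>0$ with this property: if $q$ is a saddle, $W^u(q)$ meets $N$, and $\operatorname{diam}W^u(q)\ge\delta$, then $\nu\big(\overline{W^u(f^jq)}\big)\ge c$ for all $j$.*

*Proof.* By (M), (P2) and recurrence, some $z'=f^{-l}z$ lies in a stable arc $I$ with endpoints outside $\Lambda$ and $\operatorname{diam}f^l(I)<\delta$. Take a thin rectangle $T$ around $I$, with short sides outside $\Lambda$ and $\operatorname{diam}f^l(T)<\delta$.

By (P2) there are $c>0$ and a neighborhood $N'$ of $z'$ such that, for each long side, a set of measure at least $c$ has stable arcs separating that side from $N'$ in $T$. Put $N=f^l(N')$.

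The curve $W^u(f^{-l}q)$ meets $N'$ and must leave $T$ through a long side. It therefore meets the stable curves of a set of measure at least $c$. Its closure is invariant under an iterate of $f$, so it contains every point of that set which is recurrent for this iterate. Invariance of $\nu$ finishes the proof. ∎

**Lemma 4.4.** *After decreasing $\delta$ and passing to a subsequence, $\operatorname{diam}W^u(q)\ge\delta$ for all $q\in O_n$ and all $n$.*

*Proof.* Take $\delta$ from Lemma 4.1, and call $q$ *large* if $\operatorname{diam}W^u(q)\ge\delta$. Let $\mathcal G$ be the open set of points having a neighborhood $N$ and a constant $\delta'>0$ with this property: for large $n$, if $O_n\cap N$ contains a large point, then all unstable curves of $O_n$ have diameter at least $\delta'$.

By Lemma 4.3, $\mathcal G$ has full measure for each nonatomic ergodic measure on $X$.

It also contains each periodic $p\in X$. Indeed, by (4.1), a large point of $O_n$ near $p$ gives an unstable curve of $O_n$ that inherits the property of $U$ in Corollary 3.3.

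- In case (1), its closure contains a fixed unstable branch.
- In case (2), every unstable curve of $O_n$ joins $O_n$ to $E$, or to any small neighborhood of the sink orbit.
- In case (3), it meets a fixed small absorbing half-box at a point $a$, and so do its iterates under a fixed power of $f$. If one of these curves had very small diameter, its base point would lie across the axis of $a$. That side would be repelling, and the closure of the curve would contain its unstable branch.

Each case gives a uniform lower bound.

Let $\mu_n$ be the invariant probability on $O_n$, and $\mu_n'$ its restriction to the large points. Pass to limits $\mu'\le\mu$, where $\mu'\ne0$. Since $\mu(\mathcal G)=1$, the set $\mathcal G$ meets $\operatorname{supp}\mu'$. This proves the lemma. ∎

Together with (4.1) this gives:

**(4.2)** *The branch $U$ of a visited corner lies in $M$. Every leaf crossed by $U$ is crossed by $W^u(O_n)$ for infinitely many $n$.*

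**Lemma 4.5.** *In Case I, let $Q$ be a visited corner at $p$, with branch $U$.*

*(a) If $n$ is large and $w\in O_n\cap Q$ is close to $p$, then $U$ crosses the leaf through a forward $F$-iterate of $w$.*

*(b) No $W^u(O_m)$ crosses a leaf of a periodic point of $X$, and neither does $U$.*

*(c) Near $p$, no point of $Q$ lies on the stable curve of a periodic point of $X$.*

*Proof.* For a suitable $m$, there is an arc $\alpha\subset W^u(O_m)\cap Q$ below the line $y=c$ whose $x$-coordinates cover $[c/(4C^2),c]$. A point $w\in Q$ close enough to $p$ has an iterate with $x\in[c/(2C),c/C]$ that is lower than every point of $\alpha$. If Lemma 4.2(b) applies to it, its leaf is crossed by $\alpha$ or by $U$.

When $w\in O_n$ with $n>m$, Case I excludes the first possibility. This proves (a).

If any $W^u(O_m)$ crossed a leaf of a periodic point of $X$, it would approximate the branch of a visited corner there. By (a) we would have $O_m\to O_n$ for some $n>m$. With (4.2), this proves (b). Now (c) follows from (b) and the first paragraph. ∎

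**Lemma 4.6.** *In Case II, each visited corner $Q$ at $p$ misses $M$ near $p$.*

*Proof.* By (4.2), the branch $U$ crosses no leaf of any $O_m$. So the leaves of $O_m$ in Lemma 4.2(b) rise. Given a small $t>0$, infinitely many $O_m$ have points in $Q$ with $x\in[t/2,t]$ and heights tending to zero.

Suppose $w\in M\cap Q$ is close to $p$. Take $w_n\in W^u(O_n)$ tending to $w$, and the arcs given by Lemma 4.2(a). Along a subsequence they all go left or all go right. Their heights are bounded below, and their $x$-coordinates cover a fixed interval $[t/(2C),Ct]$. They therefore cross one rising leaf of some fixed $O_m$, contradicting Case II. ∎

**Lemma 4.7.** *Every ergodic measure on $X$ is periodic, and $X$ has only finitely many periodic points.*

*Proof.* Suppose $\nu$ is a nonatomic ergodic measure on $X$.

*Positive exponent.* If $\lambda^+(\nu)>0$, take a domain from (P1) of diameter less than $\delta$, belonging to an orbit $O'$. For large $n$ it contains a point $q\in O_n$. The curve $W^u(q)$ leaves the domain, so it crosses a stable side. The leaf through $q$ has boundary points of the domain on both of its sides and misses the stable sides, so an unstable side crosses it. Thus all these $O_n$ are related to $O'$, a contradiction.

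The average upper exponent is upper semicontinuous in the measure. So $X$ carries an ergodic measure with $\lambda^+>0$, which must be periodic. Fix a periodic $p\in X$ and a visited corner at $p$, with branch $U$.

*Access to typical points.* Call a stable branch at $z$ *free* if an initial arc of it, with $z$ removed, misses $M$. We claim that $\nu$-almost every $z$ has a free branch.

Work in a small part of a block, in a chart where the local stable curves are nearly vertical graphs. Call the upper branch of $z$ *barred* if some member of $\mathcal A$ lies in the chart, strictly above $z$, and has points on both sides of $W^s_{\rm loc}(z)$. Define this likewise for lower branches.

Almost every upper branch that is not free is barred. Otherwise let $Y$ be the exceptional set, and choose a typical $z\in Y$ approached by $Y$ from both sides. By (M) and recurrence, points outside $\Lambda$ accumulate at $z$ along the branch. So do points of $M$. Hence some $w\in M$ lies in a short arc of the branch, strictly above $z$, whose endpoints are outside $\Lambda$.

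By Lemma 4.4, unstable curves of $O_n$ passing near $w$ must leave a thin rectangle around this arc through a long side. In the limit we obtain a member of $\mathcal A$ joining $w$ to a long side. It bars the upper branches of nearby points of $Y$ on that side, a contradiction. The same holds for lower branches.

Now suppose both branches of a typical $z$ are barred. For all large $n$, the two barring continua are approximated by arcs of $W^u(O_n)$. Choose local stable curves very close to that of $z$, one on each side. For large $m$, the orbit $O_m$ has a point near $z$ between these curves. Its leaf runs between them to the top or bottom of the chart, and so is crossed by one of the two arcs. Hence $O_n\to O_m$ for all large $m,n$. This contradiction proves the claim.

*Prime ends.* We next find an $F$-invariant continuum $M_0\subset M$, for a suitable $F$, that contains $p$, has positive $\nu$-measure, and misses some quadrant near $p$. By Lemmas 4.3 and 4.4, there is $c>0$ with $\nu(\overline{W^u(q)})\ge c$ for all $q\in O_n$ and large $n$.

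In Case I take $M_0=\overline U$. It contains such a $W^u(q)$ by Lemma 4.5(a), and stays on one side of the leaf through $p$ by Lemma 4.5(b). In Case II, observe that $M$ has finitely many components, each of measure at least $c$. Take the one containing $p$, and use Lemma 4.6.

The map $F$ induces an orientation preserving homeomorphism of the circle of prime ends of $S^2\setminus M_0$. An arc in this domain landing on $M_0$ determines a prime end, and different landing points give different prime ends [Ma]. The empty quadrant determines a fixed prime end. The free branches transport $\nu|_{M_0}$ to a nonzero finite invariant measure on the circle, for which almost no point is fixed. An orientation preserving circle homeomorphism with a fixed point has no such measure. This proves the first assertion.

Finally, if $X$ contained infinitely many periodic orbits, a limit of their measures would have a periodic atom. The orbits would accumulate there through a visited corner, against Lemma 4.5(c) or Lemma 4.6. ∎

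### 4.1 Proof of Theorem 2.2

Choose $F$ so that all periodic points of $X$ are direct fixed points. Let $\mathcal U$ be the finite nonempty set of branches of visited corners.

By Lemma 4.7, each forward or backward $F$-orbit in $X$ accumulates at a fixed point $q$. If the orbit avoids the visited corners near $q$, it can approach $q$ only along the axes. It then lies on $W^s(q)$ in the forward case. In the backward case it lies on an unstable branch of $q$, unless it is $q$ itself.

Dissipation gives the following estimate. At each fixed point choose $\lambda<1<\mu$ slightly larger than the two eigenvalues, with $\lambda\mu<1$. In a small $C^1$ chart straightening the stable and center curves, $F$ multiplies distance from the stable curve by at most $\mu$, and distance from the center curve by at most $\lambda$. (At a saddle the center curve is the unstable curve.) So there is $\theta>1$ such that, for each fixed $a>0$:

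**(4.3)** *A point within distance $\eta$ of the vertical axis needs at least $j=\log(1/\eta)/\log\mu-O(1)$ steps to reach $x\ge a$. An orbit segment of length at least $j$ in the box, ending in $x\ge a$, ends within $O(\eta^\theta)$ of $U_{\rm loc}$.*

**Case I.** Let $U\in\mathcal U$ be the branch of a visited corner $Q$ at $p$. Iterating the visiting points backward gives, along a subsequence, points $s_n\in O_n\cap Q$ converging to some $s\ne p$ on the vertical axis. By Lemma 4.5(c), the backward orbit of $s$ avoids the visited corners near their vertices. So $s$ lies on an unstable branch $U'$.

Backward iterates of the $s_n$ visit a corner with branch $U'$. Hence $U'\in\mathcal U$, and Lemma 4.5(a) with (3.1) gives $s_n\in\overline{U'}$ for some large $n$. Thus $U'$ meets the leaf through $p$ and has points on the side of $U$. Consequently there is an arc $J\subset U'_{\rm loc}$, an iterate of which lies in the box of $p$ and joins the vertical axis to a point on the side of $U$. We say that $U'$ *precedes* $U$.

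Every member of $\mathcal U$ has a predecessor, so there is a cycle. Choose $0<a<a'$ such that each arc $J$ in the cycle lies in $(a,a')\times\{0\}$. An *$\eta$-strand* along a branch of the cycle is an arc in its box, within distance $\eta$ of the local branch, whose $x$-coordinates range over $[a,a']$.

Let $U'$ precede $U$, and take an $\eta$-strand along $U'$ with $\eta$ small. A fixed iterate of it contains an arc in the box of $p$ that has a point within $O(\eta)$ of the vertical axis and a point with $x\ge c$, where $c>0$ is fixed. By (4.3), a further iterate contains an $O(\eta^\theta)$-strand along $U$. For small $\eta$, this is an $\eta/2$-strand.

By (4.1), some $W^u(O_m)$ contains a strand thin enough to start this process. Going repeatedly around the cycle and applying (3.1), we find that this one $W^u(O_m)$ approximates every compact arc of $U$. Lemma 4.5(a) then gives $O_m\to O_n$ for some $n>m$, a contradiction.

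**Case II.** Consider all $U\in\mathcal U$ and all points of $O_n$ in the corresponding box with $x\in[1/4,1/2]$. Let $\eta_n$ be the least distance from such a point to $U_{\rm loc}$, attained at $z_n$. Along a subsequence, $0<\eta_n\to0$, the branch $U$ is fixed, and $z_n\to u\in U\cap X$.

By Lemma 4.6, some $F^lu$ lies on the vertical axis of a fixed point $q$, as close to $q$ as we wish but different from it. Along a further subsequence, the points $F^lz_n$ lie in one corner $Q'$ at $q$. This corner is visited, so we may take $l$ so large that it misses $M$ near $F^lu$.

The point of $U_{\rm loc}$ nearest to $z_n$ belongs to $M$ by (4.2). Its image under $F^l$ is therefore outside $Q'$, and lies within $O(\eta_n)$ of $F^lz_n$. So $F^lz_n$ is within $O(\eta_n)$ of the vertical axis. By (4.3), a later iterate has $x\in[1/4,1/2]$ and lies within $O(\eta_n^\theta)$ of the branch of $Q'$. For large $n$ this contradicts the minimality of $\eta_n$. ∎

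## 5 Stable curves of Hénon maps

It remains to check (M) for the map $f$ built in Section 2.1. For quadratic maps with $|b|<1/4$, the corresponding property comes from Wiman's theorem [CP1, CP2]. For the full range we use Proposition 3.2 again. Each iterate of $H$ has finitely many fixed points, and the points of $\mathbf C^2$ with bounded orbit form a compact set [FM].

**Lemma 5.1.** *$K$ contains no connection.*

*Proof.* For saddles this is due to Ushiki [Us]; compare [BLS]. A stable branch lies in a complex strong stable manifold, an injectively immersed copy of $\mathbf C$. The points converging backward to the base of an unstable branch lie, apart from the base itself, in finitely many such copies. These are the complex unstable manifold or, at a semi-parabolic point, the repelling petals of Ueda and Hakim (see [DL]).

Along a connection, a copy of each kind would share a germ. In the space of germs of curves they would form a connected noncompact Riemann surface. Such a surface equals any copy of $\mathbf C$ that it contains. So the two curves coincide and consist of bounded orbits, contradicting Liouville's theorem. ∎

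Call a stable branch *confined* if it lies in $\Lambda$ and its base is a periodic point of $K$ or a typical point of a nonatomic ergodic measure on $K$. Let $\Gamma$ be confined. It lies in $K$, and each compact subarc $\alpha$ satisfies
$$\operatorname{diam}f^n(\alpha)=O(\beta^{n/2}).\tag{5.1}$$

Its closure is tame. Indeed, orbits in a small absorbing half-box at $p$ converge to $p$ without reaching the vertical axis, whereas a point of $\Gamma$ can converge to $p$ only if $\Gamma\subset W^s(p)$. Basins of hyperbolic sinks are excluded likewise.

**Lemma 5.2.** *Let $\nu$ be a nonatomic ergodic measure on $K$. For almost every $z$, any confined branch $\Gamma$ with $z\in L(\Gamma)$ meets $W^s_{\rm loc}(z)$ at arbitrarily large parameters. In particular, $\nu(\overline\Gamma)=0$.*

*Proof.* We show that, near $z$, a tail of $\Gamma$ cannot have points on both sides of $W^s_{\rm loc}(z')$, for nearby $z'$ in a suitable block with $W^s(z')\cap\Gamma=\varnothing$. By (P2), the points of the tail near $z$ must then lie on $W^s_{\rm loc}(z)$.

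Suppose $\lambda^+(\nu)>0$. Take a small domain around $z$ from (P1), with stable sides disjoint from $\Gamma$. By (T), $\Gamma$ meets each unstable side in an interval of parameters. So a tail of $\Gamma$ stays inside the domain, and the assertion follows.

Suppose $\lambda^+(\nu)=0$. Put $r_n=\beta^{n/6}$ and $\rho_n=\beta^{n/100}$. Along a typical orbit $z_n=f^nz_0$, Pesin charts [BP] have size and distortion controlled by arbitrarily small exponential rates, and the same is true of the expansion in them. Hence there is $N$ such that, for $n\ge N$:

- the local stable curve cuts the disk $B(z_n,\rho_n)\subset D$ along an arc $\ell_n$ whose direction varies by less than $1/10$;
- if $w\in\ell_n$ and $|w-z_n|\le\rho_n/2$, then $f^n$ maps $B(w,r_n)$ into $B(z_{2n},\rho_{2n}/4)$, and only its points on $\ell_n$ go to $\ell_{2n}$;
- $\rho_n\ge10r_n$ and $r_{2n}^2>\beta^n\operatorname{area}D$.

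Let $\alpha\subset\Lambda$ be an arc missing $W^s(z_n)$, with endpoints in such a disk $B(w,r_n)$ on opposite sides of $\ell_n$. Close it within the disk by a path crossing $\ell_n$ once. The image of this closed curve under $f^n$ crosses $\ell_{2n}$ exactly once. So it has nonzero winding number about one of the two points $w'\in\ell_{2n}$ at distance $\rho_{2n}/2$ from $z_{2n}$.

The disk $B(w',r_{2n})$ misses the image of the closing path, and each of its halves has area greater than $r_{2n}^2$. A half missing $f^n(\alpha)$ would have nonzero winding number and so lie in $f^n(D)$, whose area is too small. Therefore $f^n(\alpha)$ has a subarc with the same properties as $\alpha$, at time $2n$.

If a subarc of $\Gamma$ missing $W^s(z_N)$ joined the two halves of $B(z_N,r_N)$, we would obtain such arcs at all times $n=2^jN$. Each must leave $B(z_n,\rho_n)$, and so has diameter at least $r_n$. This contradicts (5.1). Blocks consisting of points $z_N$ with a common $N$ cover almost everything, and the assertion follows. ∎

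**Lemma 5.3.** *The closure of a confined branch $\Gamma$ contains no stable or unstable branch of a periodic point.*

*Proof.* Suppose $B\subset\overline\Gamma$ is such a branch, with $F(B)=B$. We construct an $F^2$-invariant branch $B'\subset L(B)$ with
$$F(L(B'))\cap L(B')=\varnothing.\tag{5.2}$$

By Proposition 3.2 and Lemma 3.1, $L(B)$ contains a twisted fixed point $q$ and both its unstable branches $U_\pm$. The stable branches $S_\pm$ lie in $\Lambda$. Otherwise, being exchanged by $F$, both would leave $D$ and form a crosscut with points of $\overline\Gamma$ on both sides. Then $\Gamma$ would meet $W^s(q)$ and be one of $S_\pm$, which is absurd.

By Lemma 5.1 the four branches are disjoint. The proof of Lemma 3.1 now works in both time directions. It shows that a branch in $\overline\Gamma$ accumulating at $q$ does so through an open quadrant, and that its limit set contains both branches bordering that quadrant.

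Suppose a branch $W$ of $q$ accumulates through a quadrant $Q$. Then it accumulates through whichever of $Q$ and the opposite quadrant $-Q$ it borders. For if it does not border $Q$, then $F(W)\subset L(W)$, and $F(W)$ accumulates through $-Q$.

We claim that $q\notin L(U_+)$ or $q\notin L(S_+)$. Otherwise $U_+$ accumulates through a quadrant $Q$ that it borders; label the other border $S_+$. One of $L(S_\pm)$ contains $U_+$, so $S_+$ accumulates through $Q$ or $-Q$, and hence through $Q$.

We now use an argument of Oliveira [Ol]. In the box for $F^2$, let
$$\Sigma=\{0<x,y\le1,\ xy\le1/8\}\subset Q.$$
Let $u$ and $s$ be the first points of $U_+$ and $S_+$ in $\Sigma$. By invariance, $y(u)>1/2$ and $x(s)>1/2$. Close the arcs $U_+[q,u]$ and $S_+[q,s]$ by straight segments to $q$. The two Jordan curves meet only at $q$, where they cross. This is impossible, and the claim follows.

Let $B'$ be a branch of $q$ with $q\notin L(B')$. Then $q$ is isolated in $\overline{B'}\cap F(\overline{B'})$. By (T) this intersection is $\{q\}$, which gives (5.2).

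Repeating the construction yields nested continua $L_j\subset\overline\Gamma$, each with exactly $2^j$ pairwise disjoint $F$-images. The intersection of their orbits is a nonempty compact invariant set without periodic points. It carries a nonatomic ergodic measure for $F$, and averaging over $f$ contradicts Lemma 5.2. ∎

### 5.1 Verification of (M)

By Lemma 5.3, no periodic point has a confined branch. Suppose (M) fails for a nonatomic ergodic measure. The confined branches form an invariant set of positive measure in the two-point extension of that measure. We obtain an ergodic system of confined branches $\Gamma_\omega$, with base points $z_\omega$.

An invariant measurable family of nonempty compact sets supports an invariant measure over the base [Ar, §1.6]. Take an ergodic one on $\{(\omega,z):z\in L(\Gamma_\omega)\}$, and let $\nu$ be the distribution of $z$.

If $\nu$ were nonatomic, Lemma 5.2 would give $z\in W^s(z_\omega)$ almost surely, and recurrence would give $z=z_\omega$. Then $\Gamma_\omega$ would return to its own local stable curve, contradicting injectivity. So some periodic point $p$ belongs to $N_\omega=\overline{\Gamma_\omega}$ with positive probability.

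Choose $F$ for which $p$ is a direct fixed point. By recurrence, for almost every such $\omega$, the continuum $N_\omega$ is a Hausdorff limit of $F^{n_j}(N_\omega)$ with $n_j\to\infty$. Take a small nondegenerate subcontinuum $T\subset N_\omega$ containing $p$.

The set $T$ does not lie in the vertical axis, since $p$ has no confined branch. By tameness it enters a repelling side. Every point of the unstable branch on that side is then a limit of points of $F^{n_j}(T)$. So that branch lies in $N_\omega$, contradicting Lemma 5.3. This proves (M) and completes the proof of Theorem 2.3. ∎
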